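\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

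\begin{document}

\title{Heegner points and modular forms of Selmer rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime inert in an imaginary quadratic field $K$. We attach a Galois cohomology class $\cQ_f$, a $p$-adic limit of Heegner points, to every newform $f$ of minimal tame level that is congruent to a suitable elliptic curve. The even weight of $f$, its slope and the power of $p$ in its level are arbitrary. We determine exactly when $\cQ_f$ vanishes. In particular, if the Bloch--Kato Selmer group of $f$ over $K$ has positive even dimension, then $\cQ_f\neq0$ if and only if this dimension is two and one component of the localization at $p$ is non-zero. The proof combines completed cohomology with a Kolyvagin system that carries no local condition at $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Heegner points and Heegner cycles detect Selmer groups of rank one. This article concerns the problem of finding a canonical class that does the same in \emph{rank two}.

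For elliptic curves there are two candidates. The generalized Kato classes of Darmon--Rotger \cite{DR} were shown to detect rank two by Castella--Hsieh \cite{CH}, at good ordinary primes. The mock plectic invariants of Darmon--Fornea \cite{DF} live at multiplicative primes, and Fornea--Gehrmann \cite{FG} proved that their non-vanishing forces Selmer rank two when the central $L$-value is zero; see also \cite{For}. These results are for weight two and use the ordinary filtration at $p$. We give a construction, and prove both implications, in every even weight and for every type of reduction at $p$. Our hypotheses bear only on the residual representation and the tame level.

\begin{assumptions}\label{ass1}
Let $E_{/\Q}$ be an elliptic curve of square-free conductor $N$, let $p\ge5$ be a prime of good reduction, and let $K$ be an imaginary quadratic field of discriminant $D<-4$. We suppose that
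\begin{itemize}
\item $p$ is inert in $K$ and every prime $q\mid N$ splits in $K$,
\item $a_p(E)\not\equiv0,\pm1\pmod p$,
\item $G_\Q\to\mathrm{GL}(E[p])$ is surjective,
\item for every prime $q\mid N$, the module $E[p]$ is ramified at $q$ and $q^2\not\equiv1\pmod p$.
\end{itemize}
\end{assumptions}

Let $f\in S_k(\Gamma_0(Np^s))$ be a newform of weight $k=2r\ge2$, with $s\ge0$. Embed its Hecke field in $\overline\Q_p$ and let $L$ be the extension of $\Q_p$ generated by the $a_\ell(f)$, $\ell\nmid Np$. Write $\cO$ for its valuation ring, $\varpi$ for a uniformizer and $\F=\cO/\varpi$. Let $V$ be the self-dual twist of the Galois representation of $f$ over $L$. Thus an arithmetic Frobenius at $\ell\nmid Np$ has characteristic polynomial $X^2-b_\ell X+\ell$, where $b_\ell=\ell^{1-r}a_\ell(f)$. Fix a stable lattice $T\subset V$.

\begin{assumptions}\label{ass2}
We suppose that $T/\varpi T\cong E[p]\otimes\F$.
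\end{assumptions}

Put $\delta:=-\varepsilon(E/\Q)$, where $\varepsilon$ is the root number, and let superscripts $\pm$ denote eigenspaces for $\Gal(K/\Q)$. In the first part of the paper we define a class
\[
\cQ_f\in\rH^1(K,T)^{\delta},
\]
unique up to $\cO^\times$ (Definition \ref{defQ}). The $f$-part of completed cohomology contains a unique line fixed by the normalizer of the torus $K_p^\times/\Q_p^\times$ (Proposition \ref{line}), and $\cQ_f$ is the result of evaluating this line on Heegner points of level $Np^\infty$.

In the second part we decide when $\cQ_f$ vanishes. Write $\Sel:=\rH^1_f(K,V)$ for the Bloch--Kato Selmer group and $\Sel_0\subseteq\Sel$ for the kernel of the localization at $p$. Under Assumptions \ref{ass1} and \ref{ass2} we prove:

\begin{theorem}\label{main}
We have
\[
\cQ_f\neq0\quad\iff\quad\Sel_0^{-\delta}=0\ \text{ and }\ \dim\Sel_0^{\delta}\le1.
\]
When these conditions hold, $\Sel_0\subseteq L\cdot\cQ_f$.
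\end{theorem}

To spell out the case of rank two, set $\gamma:=\delta\cdot(-1)^{\dim\Sel^\delta}$ and let
\[
\partial\colon\Sel\longrightarrow\rH^1_f(K_p,V)^\gamma\cong L
\]
be the $\gamma$-component of the localization at $p$.

\begin{corollary}\label{ranktwo}
Suppose that $\dim\Sel$ is even and positive. Then $\cQ_f\in\Sel$, and
\[
\cQ_f\neq0\quad\iff\quad\dim\Sel=2\ \text{ and }\ \partial\neq0.
\]
In this case $\cQ_f$ is a non-zero multiple of $\partial(y)x-\partial(x)y$, for any basis $x,y$ of $\Sel$.
\end{corollary}

Let $\eta$ be the quadratic character of $K$. Over $\Q$ we obtain a statement of the shape predicted in \cite{DR} for generalized Kato classes.

\begin{corollary}\label{overQ}
Suppose that $\varepsilon(E/\Q)=-1$ and $L(f\otimes\eta,r)\neq0$, so that $\cQ_f\in\rH^1(\Q,V)$.
\begin{enumerate}
\item If $L(f,r)\ne0$, then $\cQ_f\neq0$.
\item If $\dim\rH^1_f(\Q,V)\ge2$, then $\cQ_f\neq0$ if and only if $\rH^1_f(\Q,V)$ has dimension two and non-zero localization at $p$.
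\end{enumerate}
\end{corollary}

The proof has two deep inputs. One is Emerton's local-global compatibility \cite{Em}. The other is W.~Zhang's proof of Kolyvagin's conjecture modulo $p$ \cite{Zh}, which we apply to $E$ only. The descent follows Kolyvagin \cite{Ko}, McCallum \cite{Mc} and Nekov\'a\v r \cite{Ne}, but we arrange it so that the behaviour of our classes at $p$ is needed only modulo $\varpi$.

Completed cohomology was used to interpolate Kato's Euler system by Nakamura \cite{Na} and Colmez--Wang \cite{CW}, and Heegner classes were interpolated in families of finite slope in \cite{Ho,JLZ}. Recent work on Kolyvagin's conjecture and on anticyclotomic main conjectures treats higher weights \cite{LPV1,LPV2}, non-ordinary primes \cite{LZ} and potentially ordinary primes \cite{LN}. Kolyvagin's conjecture describes higher Selmer ranks through torsion classes depending on auxiliary primes, whereas $\cQ_f$ is a single class in characteristic zero.

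\begin{remark}
Our results concern Selmer ranks. We do not show that $\cQ_f$ comes from an algebraic cycle, and we do not relate it to a second derivative of a complex $L$-function. Moreover, $\cQ_f$ does not see a Selmer group of rank two that lies entirely in the $(-\delta)$-eigenspace.
\end{remark}

\begin{example}
The curve $E\colon y^2+y=x^3-x$, of conductor and discriminant $37$, has $a_5(E)=-2$ and $\varepsilon(E/\Q)=-1$. Assumptions \ref{ass1} hold for $p=5$ and $K=\Q(\sqrt{-7})$. For this or any other admissible triple, forms satisfying Assumptions \ref{ass2} exist in every even weight. Indeed, the weight $k$ local system becomes constant modulo $p$ on the curve $X_1$ defined below, and the Deligne--Serre lemma lifts the eigenvalues of $E$.
\end{example}

\section{Limits of Heegner points}

\subsection{CM points on modular curves}
Fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\cong\Z/N$. A $\Z$-basis of $\cO_K$ gives an embedding $K^\times\subset\mathrm{GL}_2(\Q)$, and a matrix $\nu\in\mathrm{GL}_2(\Z)$ representing complex conjugation. Let $G=\mathrm{PGL}_2$. Let $U^p\subset G(\A_f^p)$ be the image of the stabilizer of the pair of lattices $(\cO_K,\mathfrak N)$, and put
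\[
U_j:=U^p\times\ker\big(G(\Z_p)\to G(\Z/p^j)\big),\qquad j\ge0.
\]
Let $X_j$ be the compactified modular curve over $\Q$ of level $U_j$, and $J_j=\mathrm{Pic}^0(X_j)$. Thus $X_0=X_0(N)$. These curves have good reduction outside $Np$. They carry commuting actions of $G(\Z_p)$, of the Hecke operators $T_\ell$ for $\ell\nmid Np$, and of the Atkin--Lehner involution $w_N$. For $j\ge1$ their geometric components are indexed by $\Z_p^\times/(\Z_p^\times)^2$.

\subsubsection{The torus at $p$}
As $p$ is inert, $\sC:=K_p^\times/\Q_p^\times$ is a subgroup of $G(\Z_p)$ acting simply transitively on $\mathbb P^1(\Q_p)$. Put $\sN:=\sC\rtimes\langle\nu\rangle\subset G(\Z_p)$. If $B$ is the Borel subgroup fixing an eigenline of $\nu$, then
\begin{equation}\label{BN}
G(\Q_p)=B\cdot\sN,\qquad B\cap\sN=\langle\nu\rangle.
\end{equation}

\subsubsection{CM points}
Write $K[c]$ for the ring class field of conductor $c$ and $\tau$ for complex conjugation. Throughout, $n$ is a square-free product of primes $\ell\neq p$ inert in $K$. For such a prime $\ell\nmid n$, the ideal $\ell\cO_K$ splits completely in $K[np^j]$. The extension $K[n\ell p^j]/K[np^j]$ is totally ramified above $\ell$, and its Galois group $G_\ell\cong\Gal(K[\ell]/K[1])$ is cyclic of order $\ell+1$.

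Let $z\in\mathbb C\setminus\mathbb R$ be a fixed point of $K^\times$. Let $g_n\in G(\A_f)$ have component $\mathrm{diag}(\ell,1)$ at each $\ell\mid n$ and $1$ elsewhere, and put $x_j(n):=[z,g_n]\in X_j$.

\begin{lemma}\label{CM}
The point $x_j(n)$ is defined over $K[np^j]$. Moreover:
\begin{enumerate}
\item its conjugates over $K[n]$ are translates of it by elements of $\sC$;
\item $\sum_{\sigma\in G_\ell}\sigma x_j(n\ell)=T_\ell\,x_j(n)$;
\item for $g\in G_K$ and any place above $\ell$, the reduction of $gx_j(n\ell)$ is the image under Frobenius of the reduction of $gx_j(n)$;
\item $\tau x_j(n)=g\big(x_j(n)\cdot w_N\nu_p\big)$ for some $g\in G_K$ independent of $j$, where $\nu_p$ denotes $\nu$ viewed in $G(\Z_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Shimura reciprocity, $G_K$ acts on the points $[z,h]$ through left multiplication of $h$ by ideles of $K$. This gives the field of definition and (1). It gives (2) because $K_\ell^\times$ permutes transitively the neighbours of the standard vertex in the tree at $\ell$.

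The reduction $\bar x$ of $gx_j(n)$ is $\F_{\ell^2}$-rational. So the Eichler--Shimura relation reads $T_\ell\bar x=(\ell+1)\,\mathrm{Fr}(\bar x)$, and (3) follows from (2).

Finally, $\tau x_j(n)=[\bar z,g_n]=[z,\nu g_n]$. At a prime $q\nmid Np$, the element $\nu g_n$ lies in $K_q^\times g_nG(\Z_q)$. At $q\mid N$, both $\nu$ and $w_N$ reverse the orientation of the path defined by $(\cO_K,\mathfrak N)$ in the apartment of $K_q^\times$, so the two resulting paths differ by an element of $K_q^\times$. This proves (4).
\end{proof}

\subsection{Construction}

\subsubsection{Completed cohomology}
Let $\widetilde H$ be the $\varpi$-adic completion of $\varinjlim_jT_pJ_j\otimes\cO$, the limit being taken under pull-back. Put $W_m:=T/\varpi^mT$ and
\[
\Pi:=\Hom_{\cO[G_\Q]}(T,\widetilde H),\qquad
\overline\Pi:=\Hom_{\F[G_\Q]}(W_1,\widetilde H/\varpi).
\]
These are representations of $G(\Q_p)$. The first is $\varpi$-adically complete and torsion-free, and $\Pi/\varpi\subseteq\overline\Pi$.

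The semisimplification of $E[p]|_{G_{\Q_p}}$ is $\chi_1\oplus\chi_2$, where $\chi_1$ is unramified and $\chi_1\chi_2=\omega$ is the cyclotomic character. We have $\chi_1^2\ne1$ by Assumptions \ref{ass1}. Hence $\chi_1/\chi_2\notin\{1,\omega^{\pm1}\}$, and the smooth representations $I(\chi_i):=\Ind_B^{G(\Q_p)}(\chi_i\otimes\chi_i^{-1})$ are irreducible. In this situation we have the following.

\begin{theorem}[{\cite[Theorems 1.2.1 and 1.2.6]{Em}}]\label{LGC}
\leavevmode
\begin{enumerate}
\item $\overline\Pi$ is a finite direct sum of copies of a representation $\overline\pi$ of length two, with constituents $I(\chi_1)$ and $I(\chi_2)$.
\item $\Pi[1/p]$ is a non-zero finite direct sum of copies of the Banach representation attached to $V|_{G_{\Q_p}}$ by the $p$-adic local Langlands correspondence. The reduction of the latter has the same constituents as $\overline\pi$.
\end{enumerate}
\end{theorem}

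Emerton works with open curves for $\mathrm{GL}_2$. This makes no difference here. The contributions of the cusps and of $\rH^0$ are Eisenstein, and the centre acts trivially on the isotypic parts in question because $\det V$ is cyclotomic. For the same reason, Hochschild--Serre gives
\begin{equation}\label{levelN}
\overline\Pi^{G(\Z_p)}=\Hom_{G_\Q}\big(W_1,J_0(N)[p]\otimes\F\big).
\end{equation}
The maximal ideal of $E[p]$ is new at every $q\mid N$, and $U_q$ acts on the corresponding part of $J_0(N)[p]$ by the sign $a_q(E)$, which is read off from $E[p]|_{G_{\Q_q}}$. By multiplicity one for $p\nmid2N$ \cite[Theorem 5.2]{Ri}, the space \eqref{levelN} is therefore a line. It is spanned by the map $\iota_E$ dual to an optimal modular parametrization.

\begin{proposition}\label{line}
The $\cO$-module $\Pi^{\sN}$ is free of rank one. A generator $\iota$ reduces to a non-zero multiple of $\iota_E$, and $w_N\iota=\delta\iota$.
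\end{proposition}

\begin{proof}
By \eqref{BN}, the restriction of $I(\chi_i)$ to $\sN$ is induced from the character $\nu\mapsto\chi_i(-1)$ of a group of order two. Since $\chi_1(-1)=1$ and $\chi_2(-1)=-1$, Shapiro's lemma gives
\[
\rH^1(\sN,I(\chi_i))=0,\qquad\dim I(\chi_1)^\sN=1,\qquad I(\chi_2)^\sN=0.
\]
Thus $\dim\overline\pi^\sN\le1$. On the other hand $\overline\pi^{G(\Z_p)}\neq0$ by \eqref{levelN}. So these two spaces agree, and $\overline\Pi^\sN=\overline\Pi^{G(\Z_p)}=\F\iota_E$.

By Theorem \ref{LGC}, the representation $\Pi/\varpi$ has a finite filtration with graded pieces $I(\chi_1)$ and $I(\chi_2)$, both of which occur. Hence $\rH^1(\sN,\Pi/\varpi)=0$ and $(\Pi/\varpi)^\sN\neq0$. The vanishing shows that every map $(\Pi/\varpi^{m+1})^\sN\to(\Pi/\varpi^m)^\sN$ is onto. By completeness,
\[
\Pi^\sN/\varpi=(\Pi/\varpi)^\sN=\F\iota_E,
\]
which proves the first two claims. The involution $w_N$ acts on $\Pi^\sN$ by a sign. This sign can be computed on $\iota_E$, where it is $-\varepsilon(E/\Q)$.
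\end{proof}

\subsubsection{Image in Galois cohomology}
Fix $\iota$. For given $m$ and all large $j$, the reduction of $\iota$ comes from a $G_\Q$-equivariant map $W_m\to T_pJ_j\otimes\cO/\varpi^m$, on whose image $\sN$ acts trivially and $w_N$ acts by $\delta$. We transpose it, using the Weil pairing and $\bigwedge^2T\cong\cO(1)$, and obtain $G_\Q$-equivariant maps
\[
\psi_{m,j}\colon T_pJ_j\longrightarrow W_m.
\]
They are $\sN$-invariant and satisfy $\psi_{m,j}w_N=\delta\psi_{m,j}$. For large $j$ they are compatible with push-forward in $j$ and with reduction in $m$. The Eichler--Shimura relation gives $\psi_{m,j}T_\ell=b_\ell\psi_{m,j}$.

Choose a prime $\ell_0\nmid Np$, split in $K$, whose Frobenius acts on $E[p]$ as $-1$, and put $\theta:=T_{\ell_0}-\ell_0-1$. Since $\ell_0\equiv1\pmod p$, the operator $T_{\ell_0}$ preserves geometric components. So $\theta x_j(n)$ is a point of $J_j$. Applying $\psi_{m,j}$ to its Kummer class gives an element of $\rH^1(K[np^\infty],W_m)$, independent of large $j$. By Lemma \ref{CM}(1) this element is fixed by $G_{K[n]}$.

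The field $K$ is disjoint from $\Q(E[p])$, so $W_m$ has no non-zero invariants over any abelian extension of $K$. Inflation-restriction, used as in \cite{DF}, shows that our element descends uniquely to $K[n]$. Letting $m$ grow, we obtain classes
\[
c(n)\in\rH^1(K[n],T).
\]

\begin{definition}\label{defQ}
We set $\cQ_f:=\mathrm{cores}_{K[1]/K}\,c(1)\in\rH^1(K,T)$.
\end{definition}

For each inert prime $\ell\neq p$, fix a place of $\overline\Q$ above $\ell$ and write $\varphi$ for the action of Frobenius on $T$. Fix also a Frobenius element $\Phi\in G_{K_\ell}$ acting trivially on $K[\ell]$. It acts on $T$ as $\varphi^2$.

\begin{lemma}\label{ES}
The classes $c(n)$ are unramified outside $Np$ and have the following properties.
\begin{enumerate}
\item $\mathrm{cores}_{K[n\ell]/K[n]}\,c(n\ell)=b_\ell\,c(n)$.
\item $(gc(n\ell))(\Phi)=\varphi\cdot(gc(n))(\Phi)$ in $T/(\varphi^2-1)T$, for all $g\in G_K$.
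\item $\tau c(n)=\delta\cdot gc(n)$ for some $g\in G_K$. In particular, $\tau\cQ_f=\delta\cQ_f$.
\item Modulo $\varpi$, the class $c(n)$ is the Kummer class of the Heegner point of conductor $n$ on $E$, up to a unit independent of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Kummer classes are unramified at primes of good reduction away from $p$, and $K[np^\infty]/K[n]$ is unramified there. This gives the first assertion.

Properties (1) and (3) may be checked over $K[np^\infty]$, where they follow from Lemma \ref{CM}(2) and (4).

The primes above $\ell$ split completely in $K[np^\infty]/K[n]$ and in $K[n\ell p^\infty]/K[n\ell]$, so both sides of (2) can be computed modulo $\varpi^m$ on Kummer classes. The value at $\Phi$ of a Kummer class depends only on the reduction of the point, and does so Frobenius-equivariantly. Hence (2) follows from Lemma \ref{CM}(3).

Finally, (4) follows from Proposition \ref{line}, because $\theta$ acts on $E$ by an integer congruent to $-4$ modulo $p$.
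\end{proof}

\begin{remark}
The following comparison is not used later. When $s=1$, the locally analytic Steinberg representation of weight $k$ consists of functions on $K_p\setminus\{0\}$ that are homogeneous of degree $k-2$, taken modulo polynomials. The class of
\[
u\longmapsto(u\bar u)^{r-1}\log_p(u/\bar u)
\]
is fixed by $\sC$, and $\nu$ acts on it by $(-1)^r$. For $k=2$ this is the function integrated in \cite{DF}. For $4\mid k$ it is $\sN$-invariant, so $\cQ_f$ may be viewed as a mock plectic class of weight $k$.
\end{remark}

\section{Kolyvagin systems}

\subsubsection{Selmer groups}
At a prime $v\mid N$, Frobenius acts by $\pm q\not\equiv 1$ on the line of inertia invariants of $W_1$. So $\rH^0(K_v,W_m)=0$, and by local duality all cohomology groups of $W_m$ over $K_v$ vanish. These primes play no further role.

We also have $\rH^0(K_p,W_1)=0$, because $a_p(E)^2\not\equiv1\pmod p$. Hence $\rH^1(K_p,W_m)^\pm$ has length $2m$, the module $\rH^1(K_p,T)$ is torsion-free, and $\rH^1_f(K_p,V)^\pm$ is a line in the plane $\rH^1(K_p,V)^\pm$.

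We use global duality in two forms. The first is the \emph{reciprocity law}: the local Tate pairings of two global classes add up to zero. The second is the Poitou--Tate theorem \cite[Theorem 2.3.4]{MR}: if self-dual local conditions are imposed at all places but one, the image of the resulting group at the remaining place is its own annihilator. The pairings are $\tau$-invariant, so both statements hold on each eigenspace. In particular,
\begin{equation}\label{dims}
\dim\rH^1(K,V)^\pm=1+\dim\Sel_0^\pm,
\end{equation}
where classes with values in $T$ or $V$ are always unramified outside $Np$.

Since $\rH^0(K,W_1)=0$, the module $\rH^1(K,T)$ is free. For $i\le m$ we identify $\rH^1(K,W_i)$ with $\rH^1(K,W_m)[\varpi^i]$. An element has \emph{order} $\varpi^a$ if its annihilator is $\varpi^a\cO$.

\subsection{Kolyvagin primes}
A prime $\ell\nmid NpD$ is an \emph{$m$-Kolyvagin prime} if its Frobenius in $\Gal(K(W_m)/\Q)$ is conjugate to $\tau$. Then $\ell$ is inert in $K$ and $\ell+1\equiv b_\ell\equiv0\pmod{\varpi^m}$. Let $\cN_m$ be the set of square-free products of such primes. If $n$ has $t$ prime factors, put $\delta_n:=(-1)^t\delta$.

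For an $m$-Kolyvagin prime $\ell$, the group $G_{K_\ell}$ acts trivially on $W_m$, and
\[
\rH^1(K_\ell,W_m)=\rH^1_{\mathrm{ur}}\oplus\rH^1_{\mathrm{tr}}.
\]
Here the transverse part $\rH^1_{\mathrm{tr}}=\Hom(G_\ell,W_m)$ consists of the classes vanishing at $\Phi$. Each summand is its own annihilator. The modules $\rH^{1,\pm}_{\mathrm{ur}}$ and $\rH^{1,\pm}_{\mathrm{tr}}$ are free of rank one over $\cO/\varpi^m$, and those of equal sign are perfectly paired (see \cite{Gr,Mc}).

For $n\in\cN_m$, let
\[
S^0_m(n)\subseteq S_m(n)\subseteq\rH^1(K,W_m)
\]
be the groups of classes that are unramified outside $Npn$ and transverse at the primes dividing $n$. At $p$ we impose no condition on $S_m(n)$, and we require the classes of $S^0_m(n)$ to vanish.

\begin{lemma}\label{structure}
Let $n\in\cN_m$ and fix a sign.
\begin{enumerate}
\item We have $\len S_m(n)^\pm=m+\len S^0_m(n)^\pm$, and $S_m(n)^\pm$ contains an element of order $\varpi^m$.
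\item Let $n\ell\in\cN_m$, and suppose that $\loc_\ell\colon S_m(n)^\pm\to\rH^{1,\pm}_{\mathrm{ur}}$ is onto. Then its kernel has the same length as $S^0_m(n)^\pm$, and
\[
S^0_m(n\ell)^\pm=\{x\in S^0_m(n)^\pm:\loc_\ell x=0\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The length formula is Poitou--Tate duality at $p$. From the definitions and the vanishing of $\rH^0(K_p,W_1)$, we have $S_{m-1}(n)=S_m(n)[\varpi^{m-1}]$, and likewise for $S^0$. The length formula then gives $S_{m-1}(n)^\pm\ne S_m(n)^\pm$. This proves (1).

The first claim of (2) follows from (1). For the second, let $x\in S^0_m(n\ell)^\pm$ and $y\in S_m(n)^\pm$. Their local pairings vanish away from $\ell$, hence also at $\ell$. As $\loc_\ell y$ can be any element of $\rH^{1,\pm}_{\mathrm{ur}}$, we get $\loc_\ell x=0$. The reverse inclusion is clear.
\end{proof}

Let $x\in\rH^1(K,W_m)^\pm$ and $h\in G_{K(W_m)}$. Then
\begin{equation}\label{frob}
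x\big((\tau h)^2\big)=x(\tau h\tau)+x(h)=(1\pm\tau)x(h).
\end{equation}
Given finitely many eigenclasses, Chebotarev's theorem provides infinitely many $m$-Kolyvagin primes whose Frobenius is $\tau h$ in the Galois extension of $\Q$ that they cut out. The localizations at such a prime are computed by \eqref{frob}.

\begin{lemma}\label{cheb}
Let $x_1,\dots,x_t\in\rH^1(K,W_m)$ be eigenvectors for $\tau$, with $t\le5$. There are infinitely many $m$-Kolyvagin primes $\ell$ such that $\loc_\ell x_i$ has the same order as $x_i$ for every $i$.
\end{lemma}

\begin{proof}
Discarding zeros and passing to multiples, we may assume that each $x_i$ has order $\varpi$. The image of $G_K$ in $\mathrm{GL}(T)$ contains $-1$, the limit of the $p$-power powers of any lift of $-1\in\mathrm{GL}(E[p])$. Restriction to $H=G_{K(W_m)}$ is therefore injective on $\rH^1(K,W_m)$.

By irreducibility, $x_i(H)$ spans $W_m[\varpi]$ over $\F$. So each homomorphism $(1\pm\tau)x_i$ is non-zero on $H$. These homomorphisms factor through a common finite $\F_p$-vector space, which is not a union of $t\le p$ proper subspaces. Choose $h$ outside all the kernels and apply \eqref{frob}.
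\end{proof}

\subsection{Main theorem}
The following proposition collects what we need about Kolyvagin derivatives. We first deduce the results of the introduction from it, and give its proof in \S\ref{derivative}.

\begin{proposition}\label{KS}
For $n\in\cN_m$ there are classes $\kappa_n\in S_m(n)^{\delta_n}$, compatible with reduction in $m$, with the following properties.
\begin{enumerate}
\item $\kappa_1$ is the reduction of $\cQ_f$.
\item If $n\ell\in\cN_m$, then $\loc_\ell\kappa_{n\ell}$ and $\loc_\ell\kappa_n$ have the same order.
\item Write $\bar\kappa_n$ for the class obtained with $m=1$. Then $\loc_p\bar\kappa_n$ lies in the Kummer image of $E(K_p)\otimes\F$, and $\bar\kappa_n\neq0$ for some $n\in\cN_1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\cQ_f\ne0$.

\emph{Step 1: $\Sel_0^{-\delta}=0$.} Otherwise this space contains a class $x\in\rH^1(K,T)$ not divisible by $\varpi$. Its reduction has order $\varpi^m$ for every $m$. Take $m$ so large that $\kappa_1\ne0$, and apply Lemma \ref{cheb} to $\kappa_1$ and $x$. For the resulting prime $\ell$, the class $\loc_\ell x$ generates $\rH^{1,-\delta}_{\mathrm{ur}}$, and $\loc_\ell\kappa_\ell$ is a non-zero element of $\rH^{1,-\delta}_{\mathrm{tr}}$. So $x$ and $\kappa_\ell$ pair non-trivially at $\ell$. They pair trivially everywhere else, since $\loc_px=0$. This contradicts the reciprocity law.

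\emph{Step 2: $\Sel_0^\delta\subseteq L\cdot\cQ_f$.} Otherwise choose $x\in\Sel_0^\delta\cap\rH^1(K,T)$, not divisible by $\varpi$ and independent of $\cQ_f$. The image of
\[
(\cQ_f,x)\colon G_{K(T)}\longrightarrow T\oplus T
\]
is a $\Z_p[G_\Q]$-submodule. The $\Q_p$-algebra generated by $G_\Q$ in $\End_L(V)$ contains every trace $g+\det(g)g^{-1}$. It therefore contains $L$, and equals $\End_L(V)$ by absolute irreducibility. No non-trivial combination of $\cQ_f$ and $x$ vanishes on $G_{K(T)}$, because $-1\in\Gal(K(T)/K)$. It follows that the image is open.

We may thus choose $h\in G_{K(T)}$ with $x(h)=0$ and $(1+\delta\tau)\cQ_f(h)\ne0$. For large $m$, formula \eqref{frob} yields an $m$-Kolyvagin prime $\ell_1$ at which the reduction of $x$ vanishes and $\kappa_1$ does not. Then $\kappa_{\ell_1}\ne0$. Apply Lemma \ref{cheb} to $\kappa_{\ell_1}$ and $x$ to get a second prime $\ell_2$. The classes $\kappa_{\ell_1\ell_2}$ and $x$ pair non-trivially at $\ell_2$ and trivially elsewhere, which is again a contradiction.

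\smallskip
Conversely, suppose that $\Sel_0^{-\delta}=0$ and $\dim\Sel_0^\delta\le1$. The union of the groups $S_m^0(1)^\pm$ is a cofinitely generated $\cO$-module of corank $\dim\Sel_0^\pm$, and its $\varpi^m$-torsion is $S_m^0(1)^\pm$. So there is a constant $C$ such that, for every $m$,
\begin{equation}\label{bound}
\len S_m^0(1)^{-\delta}\le C,\qquad\len\big(S_m^0(1)^\delta/\cO y\big)\le C
\end{equation}
for some $y\in S^0_m(1)^\delta$. By Proposition \ref{KS}(3) there is a product $\ell_1\cdots\ell_t\in\cN_1$ with $\bar\kappa_{\ell_1\cdots\ell_t}\ne0$. Fix $m>tC$ and a class $y$ as in \eqref{bound}.

\emph{Step 3: exchange of primes.} We construct $m$-Kolyvagin primes $\ell_1',\dots,\ell_t'$ such that, with $n_i:=\ell_1'\cdots\ell_i'$:
\begin{itemize}
\item[(a)] $\bar\kappa_{n_i\ell_{i+1}\cdots\ell_t}\neq0$;
\item[(b)] $\loc_{\ell_i'}$ maps $S_m(n_{i-1})^\pm$ onto $\rH^{1,\pm}_{\mathrm{ur}}$ for both signs, and preserves the order of $y$.
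\end{itemize}
Suppose that $n_{i-1}$ has been found, and put $n=n_{i-1}\ell_i\cdots\ell_t$. Consider the classes in $\rH^1(K,W_1)^{-\delta_n}$ that are unramified outside $Npn$, transverse at the primes dividing $n/\ell_i$, and in the Kummer image of $E(K_p)\otimes\F$ at $p$. These conditions are self-dual, and there is no condition at $\ell_i$. By Poitou--Tate duality there is a non-zero such class $x$.

By Lemma \ref{structure}(1), choose $z^\pm\in S_m(n_{i-1})^\pm$ of order $\varpi^m$. Let $\ell'=\ell_i'$ be a prime not dividing $n$, given by Lemma \ref{cheb} for the five classes
\[
z^+,\quad z^-,\quad y,\quad x,\quad\bar\kappa_n.
\]
Then (b) holds. The classes $x$ and $\bar\kappa_{n\ell'}$ pair non-trivially at $\ell'$, and trivially away from $\ell'$ and $\ell_i$. Hence $\loc_{\ell_i}\bar\kappa_{n\ell'}\ne0$. Proposition \ref{KS}(2) now gives $\bar\kappa_{n\ell'/\ell_i}\ne0$, which is (a).

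\emph{Step 4: $\cQ_f\ne0$.} By \eqref{bound}, property (b) and Lemma \ref{structure}(2), both eigenspaces of $S_m^0(n_i)$ have length at most $C$ when $i\ge1$. When $i=0$ the same bound holds for the sign $\delta_{n_1}=-\delta$. So for $1\le i\le t$ the kernel of $\loc_{\ell_i'}$ on $S_m(n_{i-1})^{\delta_{n_i}}$ is killed by $\varpi^C$.

Assume that $\cQ_f=0$. We claim that $\varpi^{iC}\kappa_{n_i}=0$ for all $i$. This is clear for $i=0$. If it holds for $i-1$, then $\varpi^{(i-1)C}\kappa_{n_i}$ vanishes locally at $\ell_i'$, by Proposition \ref{KS}(2). It therefore lies in the kernel just considered, and the claim follows for $i$.

Since $m>tC$, we obtain $\varpi^{m-1}\kappa_{n_t}=0$. Under our identification this says that $\bar\kappa_{n_t}=0$, contradicting (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ranktwo}]
Put $d=(\dim\Sel^\delta,\dim\Sel^{-\delta})$. Suppose that $\cQ_f\ne0$. By Theorem \ref{main} and \eqref{dims}, the entries of $d$ are at most $2$ and $1$ respectively. So $d$ is $(2,0)$ or $(1,1)$.

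If $d=(2,0)$, then $\gamma=\delta$ and $\ker\partial=\Sel_0^\delta$. This kernel is non-zero, so it equals $L\cdot\cQ_f$.

If $d=(1,1)$, then $\gamma=-\delta$ and $\ker\partial=\Sel^\delta$, because $\Sel_0^{-\delta}=0$. If $\Sel_0^\delta\neq0$, it equals both $\Sel^\delta$ and $L\cdot\cQ_f$. If $\Sel_0^\delta=0$, then $\Sel^\delta=\rH^1(K,V)^\delta$ by \eqref{dims}, and this line contains $\cQ_f$.

In all cases $\partial\neq0$ and $\cQ_f$ spans $\ker\partial$, as does $\partial(y)x-\partial(x)y$.

Conversely, suppose that $\dim\Sel=2$ and $\partial\ne0$. If $\gamma=\delta$, then $d=(2,0)$ and $\dim\Sel_0^\delta=1$. If $\gamma=-\delta$, then $d=(1,1)$ and $\Sel_0^{-\delta}=0$. In both cases Theorem \ref{main} gives $\cQ_f\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{overQ}]
Here $\delta=+1$. The spaces $\Sel^+$ and $\Sel^-$ are the Selmer groups of $f$ and $f\otimes\eta$ over $\Q$. By Kato's theorem \cite[Theorem 14.2]{Ka}, each of them vanishes when the corresponding central value is non-zero. So $\Sel^-=0$, and Theorem \ref{main} says that $\cQ_f\ne0$ if and only if $\dim\Sel_0^+\le1$. Both claims follow, because $\Sel_0^+$ has codimension at most one in $\Sel^+$.
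\end{proof}

\subsection{Derivative classes}\label{derivative}

\subsubsection{The classes $\kappa_n$}
Fix a generator $\sigma_\ell$ of each $G_\ell$, and put
\[
D_\ell:=\sum_{i=0}^{\ell}i\sigma_\ell^i,\qquad D_n:=\prod_{\ell\mid n}D_\ell.
\]
Let $\Sigma\in\Z[G_K]$ be the sum of a set of representatives of $\Gal(K[1]/K)$. Let $n\in\cN_m$. By Lemma \ref{ES}(1) and the identity $(\sigma_\ell-1)D_\ell=\ell+1-\sum_i\sigma_\ell^i$, the image of $\Sigma D_nc(n)$ in $\rH^1(K[n],W_m)$ is fixed by $G_K$. It is thus the restriction of a unique class
\[
\kappa_n\in\rH^1(K,W_m).
\]
This class is unramified outside $Npn$. We have $\tau\kappa_n=\delta_n\kappa_n$, by Lemma \ref{ES}(3) and the congruence $\tau D_\ell\tau\equiv-D_\ell\pmod{\ell+1}$.

\subsubsection{The local relation}
The next lemma is a form of the computation in \cite[\S\S9--10]{Ne}. We include a proof, which uses only Lemma \ref{ES}.

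\begin{lemma}\label{local}
Let $n\ell\in\cN_m$, and let $\sigma$ be an element of the inertia group at $\ell$ lifting $\sigma_\ell$. Then
\[
\kappa_{n\ell}(\Phi)=0,\qquad\kappa_{n\ell}(\sigma)=\varphi\cdot\kappa_n(\Phi).
\]
\end{lemma}

\begin{proof}
Put $F=K[n]$ and $c'=\Sigma D_nc(n\ell)$. Let $y$ be a cocycle on $G_F$ representing $\Sigma D_nc(n)$. By Shapiro's lemma, $c'$ corresponds to a cocycle $\xi$ on $G_F$ with values in $T[G_\ell]$. Define
\[
e_0\Big(\sum t_i\sigma_\ell^i\Big)=\sum t_i\in T,\qquad e_1\Big(\sum t_i\sigma_\ell^i\Big)=\sum it_i\in W_m.
\]
The map $e_0$ induces corestriction. By Lemma \ref{ES}(1), we may change $\xi$ by a coboundary so that $e_0\xi=b_\ell y$. As $b_\ell\equiv0\pmod{\varpi^m}$, the function $e_1\xi$ is then a cocycle on $G_F$. Its restriction to $K[n\ell]$ represents $D_\ell c'$. Hence $e_1\xi$ represents the restriction of $\kappa_{n\ell}$ to $F$.

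Now restrict to $G_{K_\ell}\subset G_F$ and put $w=y(\Phi)$. Let $u\colon G_{K_\ell}\to T$ be the unramified cocycle with $u(\Phi)=\varphi w$. By Lemma \ref{ES}(2) and the local Shapiro lemma, there is $t\in T[G_\ell]$ such that
\[
\xi(g)=u(g)\sum_i\sigma_\ell^i+(g-1)t\qquad\text{for all }g\in G_{K_\ell}.
\]
Applying $e_1$, we find $\kappa_{n\ell}(\sigma)=e_0(t)$ in $W_m$. We also find $\kappa_{n\ell}(\Phi)=0$, since $\ell(\ell+1)/2$ and $\varphi^2-1$ both kill $W_m$.

Applying $e_0$ at $g=\Phi$, and using $b_\ell=\varphi+\ell\varphi^{-1}$, we find
\[
(\varphi^2-1)e_0(t)=\big(b_\ell-(\ell+1)\varphi\big)w=-\ell\varphi^{-1}(\varphi^2-1)w.
\]
The eigenvalues of $\varphi$ have complex absolute value $\sqrt\ell$, so $\varphi^2-1$ is injective on $T$. Thus $e_0(t)=-\ell\varphi^{-1}w\equiv\varphi w\pmod{\varpi^m}$. Since $w$ reduces to $\kappa_n(\Phi)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{KS}]
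Lemma \ref{local} shows that $\kappa_n$ is transverse at the primes dividing $n$, and it gives (2). Part (1) holds by definition.

By Lemma \ref{ES}(4), the class $\bar\kappa_n$ is a unit multiple of Kolyvagin's class of conductor $n$ in $\rH^1(K,E[p])$. The latter satisfies the Kummer condition at the good prime $p\nmid n$ \cite[Proposition 6.2]{Gr}. It is non-zero for some $n\in\cN_1$ by \cite[Theorem 1.1]{Zh}. That theorem applies because $p\ge5$ is a good ordinary prime not dividing $D$, the representation on $E[p]$ is surjective, and $N$ is a square-free product of primes that split in $K$ and ramify in $E[p]$.
\end{proof}

\begin{thebibliography}{LPV2}

\bibitem[CH]{CH} F.~Castella and M.-L.~Hsieh, \emph{On the nonvanishing of generalised Kato classes for elliptic curves of rank 2}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[CW]{CW} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint (2021).

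\bibitem[DF]{DF} H.~Darmon and M.~Fornea, \emph{Mock plectic points}, preprint (2023).

\bibitem[DR]{DR} H.~Darmon and V.~Rotger, \emph{Elliptic curves of rank two and generalised Kato classes}, Res. Math. Sci. \textbf{3} (2016).

\bibitem[Em]{Em} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\Q}$}, preprint (2011).

\bibitem[For]{For} M.~Fornea, \emph{Plectic Heegner classes}, arXiv:2603.28327.

\bibitem[FG]{FG} M.~Fornea and L.~Gehrmann, \emph{Iwasawa theory and mock plectic points}, preprint (2023).

\bibitem[Gr]{Gr} B.~Gross, \emph{Kolyvagin's work on modular elliptic curves}, in $L$-functions and arithmetic (Durham, 1989), Cambridge Univ. Press, 1991.

\bibitem[Ho]{Ho} B.~Howard, \emph{Variation of Heegner points in Hida families}, Invent. Math. \textbf{167} (2007).

\bibitem[JLZ]{JLZ} D.~Jetchev, D.~Loeffler and S.~L.~Zerbes, \emph{Heegner points in Coleman families}, Proc. Lond. Math. Soc. \textbf{122} (2021).

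\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[Ko]{Ko} V.~Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. \textbf{291} (1991).

\bibitem[LN]{LN} A.~Lei and P.~Neamti, \emph{Anticyclotomic Iwasawa theory at potentially ordinary primes}, arXiv:2611.03195.

\bibitem[LZ]{LZ} A.~Lei and L.~Zhao, \emph{Kolyvagin's conjecture at non-ordinary primes}, arXiv:2609.13088.

\bibitem[LPV1]{LPV1} M.~Longo, M.~R.~Pati and S.~Vigni, \emph{Kolyvagin's conjecture for modular forms}, arXiv:2412.02303.

\bibitem[LPV2]{LPV2} M.~Longo, M.~R.~Pati and S.~Vigni, \emph{Anticyclotomic Iwasawa main conjectures for modular forms}, arXiv:2603.22483.

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem[Mc]{Mc} W.~McCallum, \emph{Kolyvagin's work on Shafarevich--Tate groups}, in $L$-functions and arithmetic (Durham, 1989), Cambridge Univ. Press, 1991.

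\bibitem[Na]{Na} K.~Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. \textbf{234} (2023).

\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. \textbf{107} (1992).

\bibitem[Ri]{Ri} K.~Ribet, \emph{On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. \textbf{100} (1990).

\bibitem[Zh]{Zh} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014).

\end{thebibliography}

\end{document}
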